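\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\ba}{\mathbf a}
\newcommand{\sw}{\mathsf w}
\newcommand{\wt}{\widetilde}
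\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Nm}{N}

\begin{document}

\title[Duke's Theorem for Cubic Fields]{Duke's Theorem for Cubic Fields:\\ A Power Saving for Almost All Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the mean square of the Weyl sums of torus packets on $\SL_3(\Z)\backslash\SL_3(\R)$, taken over all cubic fields ordered by discriminant. It follows that, outside a set of fields of power-saving size, the packet of a cubic field equidistributes at a polynomial rate. Both signatures are covered. For test functions of mean zero, and in particular for cusp forms, any exponent below $1/8$ is admissible.
\end{abstract}
\maketitle

Duke's theorem \cite{duke} asserts that the closed geodesics, or the CM points, attached to the ideal classes of a quadratic field become equidistributed on the modular surface as the discriminant grows. Its proof saves a power of the discriminant. The corresponding problem in higher degree goes back to Linnik \cite{linnik}. There the ideal classes give a packet of periodic torus orbits in the space of lattices, and one again expects equidistribution with a power saving.

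For cubic fields the qualitative statement is a theorem of Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{elmv}. It covers all totally real fields, and complex fields under a splitting condition at a fixed place. The recent preprints \cite{oai4,oai6} prove equidistribution for primitive totally real fields of degrees four and six.

Much less is known about the rate. The argument of \cite{elmv} passes through the classification of invariant measures. It has an error term only for Siegel--Eisenstein series, whose periods are values of Dedekind zeta functions; for a cusp form on $\GL_3$ no such formula is expected. The results of Benoist and Oh \cite{bo}, and the effective theorems of Sarkar \cite{sarkar} on translates of a torus orbit, keep the field fixed. A footnote in \cite[Sect.~2]{elmv} points out that the periods are related to Fourier coefficients on $G_2$, in the sense of Gan, Gross and Savin \cite{ggs}, but that suitable bounds for these coefficients are lacking.

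The present paper proves a mean square bound for these coefficients and deduces a polynomial rate for almost all cubic fields. We know of no power saving in the literature, even for a single cusp form, along a set of cubic fields of positive density. We first fix the setting.\\

Let $H=\SL_3(\R)$ and $\cL=\SL_3(\Z)\backslash H$, with its invariant probability measure. Through $h\mapsto\Z^3h$ this is the space of unimodular lattices of row vectors. Let $\hgt(x)$ be the reciprocal of the length of a shortest nonzero vector of $x\in\cL$. For an integer $\ell\ge0$ put
\[
S_\ell(\varphi)^2=\sum_D\int_{\cL}\big|\hgt(x)^\ell D\varphi(x)\big|^2\dd x,
\]
where $D$ runs over the monomials of degree at most $\ell$ in a fixed basis of the Lie algebra. Let $\cS$ be the space of smooth functions for which every $S_\ell$ is finite, and $\cS_0$ the subspace of functions of integral zero. Thus $\cS$ contains $C_c^\infty(\cL)$, and $\cS_0$ contains all cusp forms.

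Let $E$ be one of the algebras $\R^3$ and $\R\times\C$. Choose a basis of $E$, so that $E$ is identified with the space of row vectors and, through its regular representation, with a subalgebra of $M_3(\R)$. Put $T=E\cap H$ and fix a Haar measure on $T$. By a \emph{cubic field} we mean a subfield $K\subset E$ with $K\otimes_\Q\R=E$. An abstract cubic field of the given signature has at least one and at most six such realizations. Write $\cO_K$ for the ring of integers and $\Delta_K$ for the absolute value of the discriminant. By \cite{dh}, the number of $K$ with $\Delta_K\le X$ has order of magnitude $X$.

The \emph{packet} of $K$ is
\[
Y_K=\{x\in\cL: x\,\cO_K\subset x\}.
\]
It consists of one compact $T$-orbit for each ideal class. The Haar measure of $T$ gives a measure $\mu_K$ on $Y_K$, whose total mass is a constant multiple of the class number times the regulator. Let $\bar\mu_K=\mu_K/\mu_K(Y_K)$. The size of the Weyl sums of the packet is measured by
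\[
\cD_\ell(K)=\sup\big\{|\bar\mu_K(\varphi)|:\ \varphi\in\cS_0,\ S_\ell(\varphi)\le1\big\}.
\]

\begin{theorem*}
For every $\varepsilon>0$ there is an integer $\ell$ with the following properties.
\begin{itemize}
\item[(1)] For $X\ge1$,
\[
\sum_{\Delta_K\le X}\cD_\ell(K)^2\ll_\varepsilon X^{3/4+\varepsilon}.
\]
\item[(2)] Let $0<\delta<1/8$ and $\delta'=\delta/(\ell+3)$. With $O_\varepsilon(X^{3/4+2\delta+\varepsilon})$ exceptions, the cubic fields with $\Delta_K\le X$ satisfy
\[
\Big|\bar\mu_K(\varphi)-\int_\cL\varphi\Big|\ll_{\varepsilon,\delta}\Delta_K^{-\delta}S_\ell(\varphi)+\Delta_K^{-\delta'}\Big|\int_\cL\varphi\Big|
\qquad\text{for all }\varphi\in\cS.
\]
\end{itemize}
\end{theorem*}

The exceptional set in (2) does not depend on $\varphi$, and it has density zero when $2\delta+\varepsilon<1/4$. We do not obtain a rate for every individual field. Nor do we expect the exponent to be sharp: the analogy with quadratic fields suggests $X^{1/2+\varepsilon}$ in (1).

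Our model is the quadratic case, where the periods are Fourier coefficients of a theta lift of half-integral weight and their mean square is accessible by the Rankin--Selberg method; see Luo, Rudnick and Sarnak \cite{lrs}. First, we lift $\varphi\in\cS_0$ to a function $\Phi$ on $G_2$ by the theta function of $E_6$. This is the correspondence of Ginzburg, Rallis and Soudry \cite{grs2}. The Fourier coefficients of $\Phi$ along the Heisenberg parabolic subgroup are indexed by binary cubic forms, and for a suitable kernel they are the periods $\mu_K$ of a smoothing of $\varphi$.

Second, we bound these coefficients in mean square. Parseval's identity on the Heisenberg group returns only the trivial bound for the periods. We apply it instead on the unipotent radical of the other maximal parabolic subgroup. There each coefficient occurs along a whole orbit of $\SL_2(\Z)$, and unfolding the orbit gains a factor $X^{1/4}$ (Section~\ref{s:mean}).

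Third, this argument needs a growth condition that $\Phi$ need not satisfy. We remove the offending term by subtracting a truncated Eisenstein series, whose coefficients vanish at every irreducible cubic form (Section~\ref{ss:trunc}).

\section{Preliminaries}

We write $e(x)=e^{2\pi ix}$. Implied constants may depend on $\varepsilon$ and on the functions under discussion, but never on $K$ or $X$.

\subsection{Test functions}\label{ss:test}

The norms $S_\ell$ make $\cS$ and $\cS_0$ smooth Fr\'echet representations of $H$. For $\kappa\in C_c^\infty(H)$ put $\kappa*\varphi(x)=\int_H\kappa(h)\varphi(xh)\dd h$. We use three standard facts.
\begin{itemize}
\item[(S1)] For every $n$ there is an $\ell$ with $\sup_x\hgt(x)^n|\varphi(x)|\ll S_\ell(\varphi)$.
\item[(S2)] For every $\ell_0$ there is an $\ell\geq \ell_0$ such that $\sum_jS_{\ell_0}(\varphi_j)^2<\infty$ for each sequence $(\varphi_j)$ in $\cS$ that is orthonormal for $S_\ell$.
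\item[(S3)] Each element of $\cS_0$ is a finite sum of functions $\kappa*\varphi$ with $\kappa\in C_c^\infty(H)$ and $\varphi\in\cS_0$.
\end{itemize}
For (S1) and (S2) see \cite[Sect.~3.7 and 5]{emv}, where a polynomially equivalent height is used. Assertion (S3) is the Dixmier--Malliavin theorem \cite{dm}.

\subsection{The groups}

\subsubsection{$E_6$}

Let $\wt G$ and $\wt\Gamma$ be the groups of real and of integral points of the simply connected Chevalley group of type $E_6$. The simple roots $\alpha_1,\alpha_3,\alpha_4,\alpha_5,\alpha_6$ form a chain, and $\alpha_2$ is attached to $\alpha_4$. The fundamental weights $\Lambda_i$ satisfy
\[
\Lambda_2=\alpha_1+2\alpha_2+2\alpha_3+3\alpha_4+2\alpha_5+\alpha_6,\qquad\Lambda_4=2\Lambda_2-\alpha_2.
\]
Let $\wt A$ be the identity component of the split torus, and let $\ba(g)\in\wt A$ be the middle factor in the Iwasawa decomposition $g=n\,\ba(g)k$. For a rational unipotent subgroup $V$, give $[V]=(V\cap\wt\Gamma)\backslash V$ its invariant probability measure and write $F_V(g)=\int_{[V]}F(vg)\dd v$.

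Let $\wt N$ and $\wt U$ be the unipotent radicals of the standard maximal parabolic subgroups that omit $\alpha_2$ and $\alpha_4$ respectively. Let $A_N,A_U\subset\wt A$ be the connected centers of their Levi subgroups. The first Levi subgroup has identity component $\wt M=\SL_6(\R)\times A_N$. The weight $\Lambda_2$ extends to a character $\nu$ of $\wt M$. The group $\wt N$ is a Heisenberg group with center $Z$, and
\[
\wt N/Z\cong\textstyle\bigwedge^3\R^6
\]
as $\SL_6(\R)$-modules, compatibly with the integral structures. The root vector of $\alpha_2$ corresponds to $e_4\wedge e_5\wedge e_6$.

\subsubsection{$G_2\times\SL_3$}

Embed $H$ in $\SL_6(\R)$ by $h\mapsto\mathrm{diag}(h,h)$. Let $L_\alpha\cong\SL_2(\R)$ consist of the elements of $\SL_6(\R)$ whose four $3\times3$ blocks are scalar. Let $L_\beta\cong\SL_2(\R)$ be the subgroup attached to the root $\alpha_2$. Both commute with $H$. The roots
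\[
\alpha_1+\alpha_3+\alpha_4,\qquad\alpha_3+\alpha_4+\alpha_5,\qquad\alpha_4+\alpha_5+\alpha_6
\]
are the outer nodes of a diagram $D_4$ with central node $\alpha_2$, and $L_\alpha$ is diagonally embedded in the product of the three corresponding copies of $\SL_2(\R)$. Hence $L_\alpha$ and $L_\beta$ generate the fixed group of triality. This is a split group $G$ of type $G_2$ commuting with $H$, and $\Gamma=G\cap\wt\Gamma$ is its group of integral points.

The connected torus $A=G\cap\wt A$ is the common kernel of $\alpha_1,\alpha_3,\alpha_5,\alpha_6$. It contains $A_N$ and $A_U$. The short and long simple roots of $G$ are $\alpha=\alpha_4|_A$ and $\beta=\alpha_2|_A$. With $\varpi=2\alpha+\beta$, and with $\rho$ the half sum of the positive roots of $G$,
\begin{equation}\label{weights}
\Lambda_2|_A=3\alpha+2\beta,\qquad\Lambda_4|_A=3\varpi,\qquad\rho=5\alpha+3\beta.
\end{equation}
Write $x_\gamma$ for the root homomorphisms of $G$ and $\mathbb K$ for its standard maximal compact subgroup. We need the following unipotent subgroups.
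\begin{itemize}
\item[(i)] $N=G\cap\wt N$ has roots $\beta,\ \alpha+\beta,\ 2\alpha+\beta,\ 3\alpha+\beta,\ 3\alpha+2\beta$, and center $Z$. It is normalized by $M=L_\alpha\times A_N$.
\item[(ii)] $U=G\cap\wt U$ has all positive roots except $\beta$. It is the radical of the parabolic subgroup $Q\supset L_\beta$. Its center $U'$ has roots $3\alpha+\beta$ and $3\alpha+2\beta$, and $L_\beta$ acts on $U'$ by the standard representation.
\item[(iii)] $U_0=N\rtimes x_\alpha(\R)=U\rtimes x_\beta(\R)$ is the maximal unipotent subgroup.
\end{itemize}
Put $A^+=\{t\in A:t^\alpha\ge1,\ t^\beta\ge1\}$. By reduction theory we may fix a compact set $\cC$ with $G=\Gamma A^+\cC$.

\subsection{Fourier coefficients}

Let $W$ be the dual of $\bigwedge^3\R^6$, with its standard lattice $W_\Z$ and Euclidean norm. The group $\wt M$ acts on the right by $w\mapsto w\circ m$. Each $w\in W$ gives a character $\psi_w(n)=e(w(n))$ of $\wt N$. For a function $F$ on $\wt\Gamma\backslash\wt G$ and $w\in W_\Z$, put $F_w(g)=\int_{[\wt N]}F(ng)\overline{\psi_w(n)}\dd n$. Then
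\begin{equation}\label{equiv}
F_w(\gamma g)=F_{w\circ\gamma}(g),\qquad F_w(mn)=\psi_{w\circ m}(n)F_w(m)
\end{equation}
for $\gamma\in\SL_6(\Z)$, $m\in\wt M$ and $n\in\wt N$.

For $(x,y)\in\R^2$ write
\[
[x,y]=(xe_1+ye_4)\wedge(xe_2+ye_5)\wedge(xe_3+ye_6)=\sum_{j=0}^3x^jy^{3-j}u_j.
\]
The $u_j$ are integral root vectors for the roots $j\alpha+\beta$, and they form a basis of the lattice in $N/Z$. The restriction of $\psi_w$ to $N$ is therefore described by the binary cubic form
\[
q(w)(x,y)=w([x,y]).
\]
We denote this restriction by $\psi_f$, where $f=q(w)$. The group $M$ acts on the right on cubic forms, and
\begin{equation}\label{disc}
q(w\circ hm)=q(w)\circ m,\qquad\disc(f\circ m)=\nu(m)^2\disc(f)\qquad(h\in H,\ m\in M).
\end{equation}
For a function $\Phi$ on $\Gamma\backslash G$ and an integral form $f$, put $\Phi_f(g)=\int_{[N]}\Phi(ng)\overline{\psi_f(n)}\dd n$. If $F$ is smooth on $\wt\Gamma\backslash\wt G$, the Fourier series of $F_Z$ on $\wt N/Z$ converges absolutely and gives
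\begin{equation}\label{restr}
\int_{[N]}F(ng)\overline{\psi_f(n)}\dd n=\sum_{w\in W_\Z,\ q(w)=f}F_w(g).
\end{equation}

\subsection{Torus packets}

\subsubsection{The fibration $\Omega\to\mathrm{Sym}^3$}\label{ss:fib}

Let $\Omega\subset W$ be the $10$-dimensional manifold of nonzero decomposable vectors. For $3\times3$ matrices $P_1,P_2$, write $(P_1|P_2)\in W$ for the exterior product of the three rows of the corresponding $3\times6$ matrix. Then
\[
q(P_1|P_2)=\det(xP_1+yP_2).
\]
Let $f=ax^3+bx^2y+cxy^2+dy^3$ with $a\ne0$. The elements of $\Omega$ above $f$ are the vectors
\begin{equation}\label{fiber}
w=a\cdot(1|-\Xi),\qquad a\det(x-\Xi)=f(x,1),
\end{equation}
and $h\in H$ acts by $\Xi\mapsto h^{-1}\Xi h$. The group $L_\alpha$ acts on $\Xi$ by fractional linear transformations.

Fix a generator $\Xi_*$ of the algebra $E$, and put $w_*=(1|-\Xi_*)$ and $f_*=q(w_*)$. Since $f_*$ is separable and $\GL_3(\R)=H\times\R^\times$, the fiber above $f_*$ is a single $H$-orbit, and the stabilizer of $w_*$ is $T$. The stabilizer of $f_*$ in $M$ is finite. Comparing dimensions, we obtain a relatively compact open neighborhood $\mathcal U$ of $1$ in $M$ such that
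\begin{equation}\label{chart}
(T\backslash H)\times\mathcal U\longrightarrow\Omega,\qquad(h,v)\mapsto w_*\circ hv,
\end{equation}
is a diffeomorphism onto an open set.

The next lemma is a version of Bhargava's parametrization of ideal classes by pairs of $3\times3$ matrices \cite{bhargava}.

\begin{lemma}\label{l:packet}
For each cubic field $K$ there are a primitive irreducible integral form $f_K$, which defines $K$ and has $|\disc f_K|=\Delta_K$, and an element $m_K\in M$, such that
\begin{itemize}
\item[(i)] $f_K\circ m_K=f_*$;
\item[(ii)] for $h\in H$, the vector $w_*\circ m_K^{-1}h^{-1}$ lies in $W_\Z$ if and only if $\Z^3h\in Y_K$;
\item[(iii)] $m_K=x_\alpha(r)tk$ with $|r|\le1/2$, $t\in A$, $t^\alpha\ge\sqrt3/2$ and $k\in L_\alpha\cap\mathbb K$.
\end{itemize}
\end{lemma}
\begin{proof}
By the Delone--Faddeev correspondence \cite{df}, there are an irreducible integral form $f$ with $|\disc f|=\Delta_K$ and a root $\Xi\in K$ of $f(x,1)$ such that
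\[
\cO_K=\Z+\Z\,a\Xi+\Z(a\Xi^2+b\Xi).
\]
The form is primitive because $\cO_K$ is maximal. Define $w$ by \eqref{fiber}. Up to sign, its coordinates are $a$, $d$ and the entries of the matrices $a\Xi$ and $a\adj\Xi$. By the Cayley--Hamilton theorem, $a\adj\Xi=a\Xi^2+b\Xi+c$. The same description applies to $w\circ h^{-1}$, with $h\Xi h^{-1}$ in place of $\Xi$. Hence $w\circ h^{-1}$ is integral if and only if $h\cO_Kh^{-1}\subset M_3(\Z)$, that is, if and only if $\Z^3h\in Y_K$.

A generator of $E$ is a triple of distinct real numbers, or a real number together with a nonreal one. Any two generators are related by an element of $\PGL_2(\R)$. Replacing $f(x,y)$ and $\Xi$ by $f(-x,y)$ and $-\Xi$ if necessary, we can therefore move $w$ to a multiple of $w_*$ by an element of $L_\alpha$. Every nonzero scalar on $W$ is realized by $M$. So $w\circ m=w_*$ for some $m\in M$, and the pair $(f,m)$ satisfies (i) and (ii). These properties persist for $(f\circ\gamma^{-1},\gamma m)$ with $\gamma\in L_\alpha\cap\Gamma=\SL_2(\Z)$, and a suitable $\gamma$ gives (iii).
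\end{proof}

\subsubsection{The mass near the cusp}

By the Brauer--Siegel theorem in fixed degree,
\begin{equation}\label{volume}
\mu_K(Y_K)\gg\Delta_K^{1/2-\varepsilon}.
\end{equation}
The following crude estimate comes from Hecke's unfolding, as in \cite{elmv}.

\begin{lemma}\label{l:cusp}
For $R\ge1$ we have $\bar\mu_K\{\hgt\ge R\}\ll R^{-3}\Delta_K^\varepsilon$.
\end{lemma}
\begin{proof}
It suffices to bound the integral over $Y_K$ of the number of nonzero vectors of length at most $1/R$. The orbit attached to a fractional ideal $\mathfrak a$ consists of the lattices $s\mathfrak a\tau$. Here $s>0$ satisfies $s^{-3}\asymp\Nm\mathfrak a\cdot\Delta_K^{1/2}$, and $\tau$ runs over $T$ modulo the group $\cO_K^1$ of units of norm one. Its contribution to the integral against $\mu_K$ is
\[
\sum_{x\in(\mathfrak a\smallsetminus0)/\cO_K^1}\vol\{\tau\in T:\|sx\tau\|\le1/R\}.
\]
As $\mathfrak a$ runs over the ideal classes, each integral ideal occurs twice as $\mathfrak b=x\mathfrak a^{-1}$. We have $|\Nm(sx)|\asymp\Nm\mathfrak b/\Delta_K^{1/2}$. So the volume vanishes unless $\Nm\mathfrak b\ll R^{-3}\Delta_K^{1/2}$, and it is always $O(\log^2\Delta_K)$. There are $O(R^{-3}\Delta_K^{1/2+\varepsilon})$ such ideals. Now use \eqref{volume}.
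\end{proof}

\section{The Theta Function on $E_6$}

Let $\wt P_1$ be the standard maximal parabolic subgroup that omits $\alpha_1$. The theta function is the value
\[
\theta(g)=\sum_{\gamma\in(\wt\Gamma\cap\wt P_1)\backslash\wt\Gamma}\ba(\gamma g)^{s\Lambda_1}\ \Big|_{s=3}
\]
of the meromorphically continued Eisenstein series. It is a spherical automorphic form in the minimal representation; see \cite{grs1} and \cite{gmv}, where it is denoted $E^{E_6}_{\alpha_1;3/2}$. The formulas of this section are known in various forms \cite{grs1,kp}. We derive them because the exact exponents matter.

\subsection{Constant terms}

\begin{proposition}\label{p:const}
There are constants $c_1\ne0$ and $c_2$ with the following properties.
\begin{itemize}
\item[(i)] The constant term of $\theta$ along the Borel subgroup is
\[
c_1\ba^{\Lambda_4+\alpha_2}+c_2\ba^{\Lambda_4}\log\ba^{\alpha_4}+\sum_\mu c_\mu\ba^{\Lambda_4+\mu},
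\]
where $\mu$ runs over a finite subset of the span of $\alpha_1,\alpha_3,\alpha_5,\alpha_6$.
\item[(ii)] The function $\theta''=\theta_{\wt N}-c_1\ba^{2\Lambda_2}$ satisfies $\theta''(zg)=z^{\Lambda_4}\theta''(g)$ for $z\in A_N$.
\item[(iii)] For $z\in A_U$ we have $\theta_{\wt U}(zg)-z^{\Lambda_4}\theta_{\wt U}(g)=c_2z^{\Lambda_4}\log(z^{\alpha_4})\,\ba(g)^{\Lambda_4}$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\zeta^*$ be the completed Riemann zeta function, $\wt\rho$ the half sum of the positive roots of $\wt G$, and $|\gamma|$ the height of a root $\gamma$. By Langlands' formula, the Borel constant term of the Eisenstein series is
\[
\sum_\sw\ba^{\sw(s\Lambda_1-\wt\rho)+\wt\rho}\prod_{\gamma>0,\ \sw\gamma<0}\frac{\zeta^*(s-|\gamma|)}{\zeta^*(s-|\gamma|+1)}.
\]
The sum is over the Weyl elements with $\sw\alpha_i>0$ for $i\ne1$. Their inversion sets are the lower order ideals in the set of the sixteen positive roots that involve $\alpha_1$.

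At $s=3$ the factor attached to $\gamma$ has a simple pole if $|\gamma|=2$, has a simple zero if $|\gamma|=4$, and is otherwise finite and nonzero. Among the sixteen roots, one has height $2$ and two have height $4$. So a term vanishes if its ideal contains both roots of height $4$. The remaining elements are
\[
1,\quad s_1,\quad s_3s_1,\quad s_4s_3s_1,\quad s_5s_4s_3s_1,\quad s_6s_5s_4s_3s_1,\quad s_2s_4s_3s_1.
\]
At $s=3$ their exponents are $\Lambda_4$ plus, respectively,
\[
2\alpha_1+\alpha_3,\quad\alpha_3,\quad0,\quad0,\quad\alpha_5,\quad\alpha_5+2\alpha_6,\quad\alpha_2.
\]
Only the third and fourth terms have poles. The ratio of their coefficients tends to $-1$, and their exponents differ by $(s-3)\alpha_4$. So the poles cancel and leave the logarithmic term. The last coefficient contains one pole and one zero, so its limit $c_1$ is nonzero. This proves (i).

An automorphic form is zero if all its cuspidal components vanish \cite[Prop.~I.3.4]{mw}. The functions $\theta_{\wt N}$, $\theta_{\wt U}$, $\ba^{2\Lambda_2}$ and $\ba^{\Lambda_4}$ have no cuspidal component along a nonminimal parabolic subgroup. It is therefore enough to check (ii) and (iii) on Borel constant terms. There they follow from (i), since $\Lambda_4+\alpha_2=2\Lambda_2$.
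\end{proof}

\subsection{Fourier coefficients of rank one}

Let $w_0=(0|1)\in\Omega$. Its stabilizer $J$ in $\SL_6(\R)$ is the group of block upper triangular matrices with both diagonal blocks in $\SL_3(\R)$. It contains $H$.

\begin{lemma}\label{l:min}
\emph{(i)} $\theta_w=0$ unless $w\in\Omega\cup\{0\}$. \emph{(ii)} For each integer $n\ne0$, the function $\theta_{nw_0}$ is left invariant under $J$.
\end{lemma}
\begin{proof}
We apply \cite[Thm.~A]{ggkps} to the minimal automorphic form $\theta$ and the root $\alpha_2$. It says that $\theta_w$ vanishes unless $w$ is conjugate under the Levi subgroup to a multiple of $w_0$. This is (i). It also says that $\theta_{nw_0}$ equals the Fourier coefficient of $\theta$ along the full maximal unipotent subgroup, for the character of frequency $n$ on $\alpha_2$ and frequency zero on the other simple roots. So $\theta_{nw_0}$ is left invariant under the upper unipotent subgroup of $\SL_6(\R)$. By \eqref{equiv} it is also invariant under $\SL_3(\Z)\times\SL_3(\Z)$. These two groups generate $J$.
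\end{proof}

\begin{proposition}\label{p:whit}
There is a constant $C\ne0$ such that, for primitive $w\in\Omega\cap W_\Z$ and $m\in\wt M$,
\[
\theta_w(m)=C\,\nu(m)^2\,\|w\circ m\|^{-1}e^{-2\pi\|w\circ m\|}.
\]
\end{proposition}
\begin{proof}
The primitive vectors of $\Omega\cap W_\Z$ form one orbit of $\SL_6(\Z)$, so by \eqref{equiv} we may take $w=w_0$.

Take the constant term of $\theta$ along the standard parabolic subgroup whose Levi subgroup has the single simple root $\alpha_2$, and restrict it to $L_\beta$. This is an automorphic form $F(x+iy)$ on the modular surface, orthogonal to the cusp forms. By the proof of Lemma~\ref{l:min}, its first Fourier coefficient is $\theta_{w_0}|_{L_\beta}$. By Proposition~\ref{p:const}(i), its constant term is $c_1y+O(\log y)$.

The function $\log(y^{1/2}|\eta(x+iy)|^2)$ of Kronecker's limit formula is also orthogonal to the cusp forms. It has constant term $\frac12\log y-\frac\pi6y$ and first coefficient $-e^{-2\pi y}$. Put $C=6c_1/\pi$. Then $F+C\log(y^{1/2}|\eta|^2)$ is a square-integrable automorphic form orthogonal to the cusp forms, and so it is constant. Thus
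\begin{equation}\label{torus}
\theta_{w_0}(t)=C\,t^{\Lambda_4}\exp(-2\pi t^{\alpha_2})
\end{equation}
for $t\in\wt A\cap L_\beta$.

By Lemma~\ref{l:min}(ii),
\begin{equation}\label{viaU}
\theta_{nw_0}(g)=\int_0^1\theta_{\wt U}(x_\beta(x)g)e(-nx)\dd x\qquad(n\neq0),
\end{equation}
because $\wt Ux_\beta(\R)$ is the product of $\wt N$ and the unipotent radical of $J$. Proposition~\ref{p:const}(iii) now gives $\theta_{w_0}(zg)=z^{\Lambda_4}\theta_{w_0}(g)$ for $z\in A_U$. Since $\wt A=(\wt A\cap J)A_U(\wt A\cap L_\beta)$, formula \eqref{torus} holds on all of $\wt A$.

Finally, let $m\in\wt M$ and $t=\ba(m)$. Then $\theta_{w_0}(m)=\theta_{w_0}(t)$, $\|w_0\circ m\|=t^{\alpha_2}$ and $t^{\Lambda_4}=\nu(m)^2t^{-\alpha_2}$.
\end{proof}

\subsection{Theta kernels}

Let $\cV$ be the span of the functions
\[
g\longmapsto\int_{\wt G}(D\theta)(gg')\dd\sigma(g').
\]
Here $D$ is a left invariant differential operator, and $\sigma$ is a complex measure with $\int\|g'\|^n\dd|\sigma|<\infty$ for all $n$. The space $\cV$ is stable under such operators and under right convolution with such measures. Its elements have uniform moderate growth.

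These operations commute with left translations. So every $\Theta\in\cV$ satisfies Lemma~\ref{l:min} and \eqref{viaU}, and by Proposition~\ref{p:const} it has the first two of the following properties.
\begin{itemize}
\item[(V1)] $\Theta_{\wt N}=\Theta'+\Theta''$, where both terms have moderate growth, $\Theta'$ is left invariant under $H$, and $\Theta''(zg)=z^{\Lambda_4}\Theta''(g)$ for $z\in A_N$.
\item[(V2)] For $z\in A_U$, the function $\Theta_{\wt U}(zg)-z^{\Lambda_4}\Theta_{\wt U}(g)$ of $g$ is left invariant under $H$.
\item[(V3)] There is a $B$ such that, for all $n$, all $t\in A^+$ and all $g_0\in\cC$,
\[
|(\Theta-\Theta_{\wt U})(tg_0)|\ll_nt^{B(\alpha+\beta)-n\alpha},\qquad|(\Theta-\Theta_{\wt N})(tg_0)|\ll_nt^{B(\alpha+\beta)-n\beta}.
\]
\end{itemize}
Property (V3) is the approximation of a function of uniform moderate growth by its constant term along a maximal parabolic subgroup \cite[Lemma~I.2.10]{mw}.

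\begin{lemma}\label{l:kernel}
For each $\omega\in C_c^\infty(\Omega)$ there is a $\Theta\in\cV$ such that $\Theta_w(m)=\nu(m)^2\omega(w\circ m)$ for all primitive $w\in\Omega\cap W_\Z$ and all $m\in\wt M$.
\end{lemma}
\begin{proof}
Since $\Omega$ is a closed submanifold of $W\smallsetminus0$, the function $C^{-1}\|w\|e^{2\pi\|w\|}\omega(w)$ extends to an element of $C_c^\infty(W)$. Write the extension as $\int\varrho(x)e(w(x))\dd x$, with $\varrho$ a Schwartz function on $\bigwedge^3\R^6$. Regard this space as a sum of root spaces in the Lie algebra of $\wt N$, and put $\Theta(g)=\int\theta(g\exp x)\varrho(x)\dd x$. The claim follows from \eqref{equiv} and Proposition~\ref{p:whit}.
\end{proof}

\section{Mean Square of Fourier Coefficients on $G_2$}\label{s:mean}

This section involves only the group $G$. Let $t_y\in A\cap L_\beta$ be the element with $t_y^\beta=y$, so that $t_y^\alpha=y^{-1/2}$. In the coordinates $l=x_\beta(x)t_yk'$, the Haar measure of $L_\beta$ is $y^{-2}\dd x\dd y\dd k'$. Let $\cB\subset L_\beta$ be the compact neighborhood of $1$ given by $|x|\le1$ and $1/2\le y\le2$.

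\begin{definition}
A Borel function $\Phi$ on $\Gamma\backslash G$ has \emph{tempered growth} if, for every $\varepsilon>0$, we have $|\Phi(tg_0)|\ll t^{(1+\varepsilon)\rho}$ for all $t\in A^+$ and $g_0\in\cC$.
\end{definition}

\begin{proposition}\label{p:mean}
Suppose that $\Phi$ has tempered growth. Uniformly for $k\in\mathbb K$ and for $t\in A$ with $t^\alpha\gg1$ and $t^{3\alpha+\beta}\ll1$,
\begin{equation}\label{mean}
\int_\cB\int_0^1\sum_{f(1,0)\ne0}\big|\Phi_f(x_\alpha(r)\,t\,l\,k)\big|^2\dd r\dd l\ \ll\ t^{\alpha+(1-\varepsilon)\beta}.
\end{equation}
\end{proposition}
\begin{proof}
Put $\lambda=t^\alpha$ and $y=t^\beta$, and write $t=t_yz$ with $z\in A_U$. The hypotheses give
\begin{equation}\label{range}
\lambda\gg1,\qquad\lambda^3y\ll1,\qquad y^{1/2}\ll z^\alpha=\lambda y^{1/2}\ll1.
\end{equation}

(1) We express the left side of \eqref{mean} in terms of $U$. For a character $\chi$ of $[U']$, put $\Phi_\chi(g)=\int_{[U']}\Phi(ug)\overline{\chi(u)}\dd u$. For $l\in L_\beta$ put
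\[
F(l)=\int_{[U]}|\Phi(ulzk)|^2\dd u,\qquad F_\chi(l)=\int_{[U]}|\Phi_\chi(ulzk)|^2\dd u.
\]
Parseval's identity gives $F=\sum_\chi F_\chi$. For $\gamma\in L_\beta\cap\Gamma=\SL_2(\Z)$ we have $F_\chi(\gamma l)=F_{\chi\circ\Ad\gamma}(l)$.

For an integer $a\ne0$, let $\chi_a$ be the character that is trivial on $Z$ and has frequency $a$ on the root $3\alpha+\beta$. It is fixed by $U_0$. Put $F^\sharp=\sum_{a\ne0}F_{\chi_a}$. The Fourier coefficients of $\Phi_{\chi_a}$ on $N/Z$ are the $\Phi_f$ with $f(1,0)=a$. Using both decompositions of $U_0$, we find
\[
\int_0^1F^\sharp(x_\beta(x)l)\dd x=\sum_{a\ne0}\int_{[U_0]}|\Phi_{\chi_a}(ulzk)|^2\dd u=\int_0^1\sum_{f(1,0)\ne0}|\Phi_f(x_\alpha(r)lzk)|^2\dd r.
\]
Since $z$ commutes with $L_\beta$, the left side of \eqref{mean} equals
\begin{equation}\label{strip}
\int_\cB\int_0^1F^\sharp(x_\beta(x)t_yl)\dd x\dd l=2y\int_{\SO(2)}\int_{y/2}^{2y}\int_0^1F^\sharp(x_\beta(x)t_Yk')\dd x\,\frac{\mathrm dY}{Y^2}\dd k'.
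\end{equation}

(2) We fold up the integral on the right. The stabilizer of $\chi_a$ in $\SL_2(\Z)$ is $x_\beta(\Z)$, and $\chi_a$ is conjugate to $\chi_{a'}$ only if $a'=\pm a$. Hence
\[
\sum_{\gamma\in x_\beta(\Z)\backslash\SL_2(\Z)}F^\sharp(\gamma l)\le2F(l).
\]
Since $y\ll1$, a point of the upper half plane with imaginary part in $[y/2,2y]$ is equivalent to a point of the standard fundamental domain with imaginary part at most $Y_0$, where $Y_0\asymp1/y$. So \eqref{strip} is
\begin{equation}\label{folded}
\ll y\int_{\SO(2)}\int_{\sqrt3/2}^{Y_0}\int_{[U_0]}|\Phi(u\,t_Yz\,k'k)|^2\dd u\,\frac{\mathrm dY}{Y^2}\dd k'.
\end{equation}

(3) We bound the innermost integral. By tempered growth, $|\Phi|^2$ is majorized on $G$ by a multiple of the convergent Eisenstein series
\[
\sum_{\gamma\in(\Gamma\cap U_0)\backslash\Gamma}\ba(\gamma g)^{(2+\varepsilon)\rho}.
\]
Its constant term along $U_0$ is a linear combination of the functions $\ba^{\rho+(1+\varepsilon)\sw\rho}$, with $\sw$ in the Weyl group of $G$. Write $\rho+\sw\rho=i\alpha+j\beta$. The twelve pairs $(i,j)$ are
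\begin{gather*}
(0,0),\ (1,0),\ (4,1),\ (6,2),\ (9,4),\ (10,5),\ (10,6),\\
(0,1),\ (1,2),\ (4,4),\ (6,5),\ (9,6).
\end{gather*}
By \eqref{range}, we have $(t_Yz)^{\varepsilon\sw\rho}\ll y^{-O(\varepsilon)}$ in the range of integration. Thus \eqref{folded} is
\[
\ll y^{1-O(\varepsilon)}\sum_{(i,j)}\int_{\sqrt3/2}^{Y_0}(\lambda y^{1/2})^i\,Y^{j-i/2-1}\,\frac{\mathrm dY}Y.
\]
If $j-i/2-1\le0$, the integral is $O(y^{-\varepsilon})$ by \eqref{range}. The other pairs are $(1,2)$, $(4,4)$, $(6,5)$ and $(9,6)$. For these the integral is $O(\lambda^iy^{i-j+1})$, that is, of order at most
\[
\lambda,\qquad\lambda^4y,\qquad\lambda^6y^2,\qquad\lambda^9y^4
\]
respectively. Each is $O(\lambda)$ by \eqref{range}. We obtain the bound $\lambda y^{1-O(\varepsilon)}$, which is \eqref{mean}.
\end{proof}

\begin{remark}
For bounded $\Phi$, Bessel's inequality on $[N]$ bounds the left side of \eqref{mean} by $O(1)$. A typical field of discriminant $X$ will correspond to $t^\alpha\asymp1$ and $t^\beta\asymp X^{-1/4}$. The whole saving in the Theorem is thus the factor $y$ in \eqref{strip}.
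\end{remark}

\section{The Theta Lift to $G_2$}

For $\Theta\in\cV$ and $\varphi\in\cS_0$, define
\[
\Phi(g)=\Phi(g;\Theta,\varphi)=\int_\cL\varphi(h)\Theta(hg)\dd h,\qquad g\in G.
\]
The integral converges by (S1) and defines a smooth function on $\Gamma\backslash G$. Its derivatives are the lifts of $\varphi$ by the derivatives of $\Theta$.

\subsection{The torus periods}

\begin{proposition}\label{p:period}
There is a compact neighborhood $\mathcal U_1$ of $1$ in $M$ with the following property. For each $\kappa\in C_c^\infty(H)$ there is a $\Theta\in\cV$ such that, for all $\varphi\in\cS_0$, all cubic fields $K$ and all $v\in\mathcal U_1$,
\[
\Phi_{f_K}(m_Kv)=\nu(m_Kv)^2\,\mu_K(\kappa*\varphi).
\]
\end{proposition}
\begin{proof}
Choose $\omega_1\in C_c^\infty(\mathcal U)$ equal to $1$ on a compact neighborhood $\mathcal U_1$ of $1$. In the chart \eqref{chart}, define $\omega\in C_c^\infty(\Omega)$ by
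\[
\omega(w_*\circ hv)=\omega_1(v)\int_T\kappa(\tau h)\dd\tau.
\]
Let $\Theta$ be the kernel attached to $\omega$ by Lemma~\ref{l:kernel}. Since $f_K$ is primitive, so is every $w\in W_\Z$ above it. By \eqref{restr} and Lemma~\ref{l:min}(i),
\[
\Phi_{f_K}(m_Kv)=\nu(m_Kv)^2\int_\cL\varphi(h)\sum_{w\in\Omega\cap W_\Z,\ q(w)=f_K}\omega(w\circ hm_Kv)\dd h.
\]

By Lemma~\ref{l:packet}, the vectors in the sum are the $w_*\circ m_K^{-1}h_0^{-1}$, where $h_0\in H/T$ and $\Z^3h_0\in Y_K$. The corresponding term is $\int_T\kappa(\tau h_0^{-1}h)\dd\tau$. The orbits of $\SL_3(\Z)$ on these vectors match the $T$-orbits in $Y_K$. Put $T_0=T\cap h_0^{-1}\SL_3(\Z)h_0$. The orbit of $h_0$ contributes
\[
\int_{T_0\backslash H}\varphi(h_0h)\int_T\kappa(\tau h)\dd\tau\dd h=\int_{T_0\backslash T}(\kappa*\varphi)(h_0\tau)\dd\tau
\]
to the integral over $\cL$. The sum of these finitely many terms is $\mu_K(\kappa*\varphi)$.
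\end{proof}

\subsection{The growth of the lift}

Define
\[
\Psi(g)=\int_\cL\varphi(h)\Theta_{\wt U}(hg)\dd h,\qquad g\in G.
\]

\begin{lemma}\label{l:psi}
The function $\Psi$ is left invariant under $L_\beta U$ and under $\Gamma\cap Q$. It satisfies $|\Psi(g)|\ll\ba(g)^{3\varpi}$.
\end{lemma}
\begin{proof}
The invariance under $U$ and $\Gamma\cap Q$ is clear. For $n\ne0$, formula \eqref{viaU} and Lemma~\ref{l:min}(ii) give
\[
\int_0^1\Psi(x_\beta(x)g)e(-nx)\dd x=\int_\cL\varphi(h)\Theta_{nw_0}(hg)\dd h=\Theta_{nw_0}(g)\int_\cL\varphi=0.
\]
So $\Psi$ is left invariant under $x_\beta(\R)$. Together with $\SL_2(\Z)$, this group generates $L_\beta$. By (V2), \eqref{weights} and $\int\varphi=0$, we have $\Psi(zg)=z^{3\varpi}\Psi(g)$ for $z\in A_U$. The bound follows from $G=UL_\beta A_U\mathbb K$.
\end{proof}

\begin{lemma}\label{l:growth}
For $t\in A^+$ and $g_0\in\cC$ we have $|(\Phi-\Psi)(tg_0)|\ll t^{(3+\varepsilon)\beta}$.
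\end{lemma}
\begin{proof}
Let $\mathcal F\subset H$ be a fundamental domain inside a Siegel set. For $g\in\wt G$ put $\Theta^\varphi(g)=\int_{\mathcal F}\varphi(h)\Theta(gh)\dd h$. By (S1), $\Theta^\varphi\in\cV$. Since $H$ commutes with $G$, the functions $\Phi$ and $\Psi$ are the restrictions to $G$ of $\Theta^\varphi$ and $(\Theta^\varphi)_{\wt U}$.

Let $0<\varepsilon<1$. If $t^\alpha\ge t^{\varepsilon\beta}$, the first estimate in (V3) gives $(\Phi-\Psi)(tg_0)=O(1)$.

Suppose that $t^\alpha\le t^{\varepsilon\beta}$. By the second estimate in (V3), by (V1) and by $\int\varphi=0$,
\[
\Phi(tg_0)=\int_{\mathcal F}\varphi(h)\Theta''(tg_0h)\dd h+O(1).
\]
Write $t=zt'$ with $z\in A_N$ and $t'\in A\cap L_\alpha$. Then $z^{\Lambda_4}=t^{3\beta+9\alpha/2}$, and $\|t'\|$ is bounded by a multiple of a fixed power of $t^\alpha$. So $\Phi(tg_0)\ll t^{3\beta+B'\alpha}$ with $B'$ independent of $\varepsilon$. By Lemma~\ref{l:psi}, $\Psi(tg_0)\ll t^{3\beta+6\alpha}$. Both bounds are $O(t^{(3+O(\varepsilon))\beta})$.
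\end{proof}

\subsection{The truncation}\label{ss:trunc}

Since $3\varpi=\rho+\alpha$, the term $\Psi$ may violate tempered growth. We subtract it in the manner of Arthur's truncation \cite{arthur}.

\begin{proposition}\label{p:trunc}
There is a function $\Phi^\flat$ on $\Gamma\backslash G$ of tempered growth such that $\Phi^\flat_f=\Phi_f$ for every irreducible integral form $f$.
\end{proposition}
\begin{proof}
Let $R$ be a large constant. Put $\Psi_R(g)=\Psi(g)$ if $\ba(g)^\varpi\ge R$, and $\Psi_R(g)=0$ otherwise. This function has the invariance properties of Lemma~\ref{l:psi}. Define
\[
\cE(g)=\sum_{\gamma\in(\Gamma\cap Q)\backslash\Gamma}\Psi_R(\gamma g),\qquad\Phi^\flat=\Phi-\cE.
\]

(1) We prove that $\Phi^\flat$ has tempered growth. The $7$-dimensional representation of $G$ has a $\Gamma$-stable lattice with a basis $v_1,\dots,v_7$ of weights
\[
2\alpha+\beta,\quad\alpha+\beta,\quad\alpha,\quad0,\quad-\alpha,\quad-\alpha-\beta,\quad-2\alpha-\beta.
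\]
The group $Q$ is the stabilizer of $\R v_1$, and $\ba(g)^{-\varpi}=\|g^{-1}v_1\|$ for a suitable $\mathbb K$-invariant norm. The coset of $\gamma$ is determined by the primitive vector $v=\gamma^{-1}v_1=\sum n_iv_i$. Its term in $\cE(g)$ is $O(\|g^{-1}v\|^{-3})$, and it vanishes unless $\|g^{-1}v\|\le1/R$. In particular, the sum is locally finite.

Let $g=tg_0$ with $t\in A^+$ and $g_0\in\cC$, so that $\|g^{-1}v\|\asymp\|t^{-1}v\|$. If $R$ is large enough in terms of $\cC$, only vectors with $n_4=\dots=n_7=0$ contribute. A nontrivial coset then has $(n_2,n_3)\ne(0,0)$. There is no such vector with $\|t^{-1}v\|\le r$ unless $r\gg t^{-\alpha-\beta}$, and in that case their number is
\[
\ll rt^{2\alpha+\beta}\cdot rt^{\alpha+\beta}\cdot(1+rt^\alpha).
\]
Summing over dyadic $r$ with $t^{-\alpha-\beta}\ll r\ll1$, we see that the nontrivial cosets contribute
\[
\ll t^{4\alpha+3\beta}+t^{4\alpha+2\beta}\log(2t^{\alpha+\beta})\ll t^\rho.
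\]
The trivial coset contributes $\Psi(g)$, except when $t$ lies in a bounded set. Lemma~\ref{l:growth} now gives $|\Phi^\flat(tg_0)|\ll t^{(1+\varepsilon)\rho}$.

(2) We prove that $\cE_f=0$ for irreducible $f$. For $\gamma\in\Gamma$ put $N_\gamma=N\cap\gamma^{-1}Q\gamma$. Unfolding writes $\cE_f(g)$ as a sum of integrals
\[
\int_{(\Gamma\cap N_\gamma)\backslash N}\Psi_R(\gamma ng)\overline{\psi_f(n)}\dd n.
\]
The unipotent group $\gamma N_\gamma\gamma^{-1}$ lies in $L_\beta U$. So $\Psi_R(\gamma ng)$ is left invariant under $N_\gamma$ as a function of $n$, and it suffices to show that $\psi_f$ is nontrivial on $N_\gamma$.

By the Bruhat decomposition, $\gamma\in Q\sw u$ with $\sw$ in the Weyl group and $u$ a rational point of $U_0$. Then $N_\gamma=u^{-1}(N\cap\sw^{-1}Q\sw)u$. Exactly two long roots are missing from $Q$, and they form an angle of $60^\circ$. The long roots $\beta$ and $3\alpha+\beta$ form an angle of $120^\circ$. Hence $\sw^{-1}Q\sw$ contains the root group of at least one of them. Their root vectors in $N/Z$ are $[0,1]$ and $[1,0]$, and $u$ acts on $N/Z$ through a rational element of $L_\alpha$. So the image of $N_\gamma$ in $N/Z$ contains a line $\R\cdot[x,y]$ with $(x,y)\in\Q^2\smallsetminus0$. The character $\psi_f$ has frequency $f(x,y)$ on this line, and $f(x,y)\ne0$ because $f$ is irreducible.
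\end{proof}

\section{Equidistribution of Torus Packets}

\subsection{The mean square of the periods}

\begin{proposition}\label{p:main}
For $\varphi\in\cS_0$ and $X\ge1$,
\[
\sum_{X<\Delta_K\le2X}|\mu_K(\varphi)|^2\ll_{\varphi,\varepsilon}X^{7/4+\varepsilon}.
\]
\end{proposition}
\begin{proof}
By (S3) it suffices to prove the bound for $\kappa*\varphi$. Let $\Theta$ be as in Proposition~\ref{p:period}, and let $\Phi$ be the lift of $\varphi$. Put
\[
\Sigma(g)=\sum_{f\text{ irreducible}}|\Phi_f(g)|^2.
\]
This function is left invariant under $x_\alpha(\Z)$.

The Sobolev inequality on the $3$-dimensional group $L_\beta$ gives, for $g\in G$ and $k\in\mathbb K$,
\[
|\Phi_f(gk)|^2\ll\sum_D\int_\cB|(D\Phi)_f(glk)|^2\dd l.
\]
Here $D$ runs over a basis of the left invariant differential operators of order at most two on $G$, and the implied constant is absolute. Each $D\Phi$ is a theta lift of $\varphi$. By Proposition~\ref{p:trunc}, its coefficients at irreducible forms are those of a function of tempered growth. An irreducible form has $f(1,0)\ne0$. So Proposition~\ref{p:mean} gives
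\begin{equation}\label{sigma}
\int_0^1\Sigma(x_\alpha(r)tk)\dd r\ll t^{\alpha+(1-\varepsilon)\beta}\qquad\text{if }t^\alpha\gg1\text{ and }t^{3\alpha+\beta}\ll1.
\end{equation}

Let $X<\Delta_K\le2X$ and $v\in\mathcal U_1$, and write $m_Kv=x_\alpha(r)tk$ with $t\in A$ and $k\in L_\alpha\cap\mathbb K$. We claim that
\begin{equation}\label{region}
t^\alpha\gg1,\qquad|r|\ll t^\alpha,\qquad t^{3\alpha+2\beta}\asymp X^{-1/2},\qquad t^{3\alpha+\beta}\ll1.
\end{equation}
The first two bounds follow from Lemma~\ref{l:packet}(iii), since $v$ lies in a compact set. The third follows from \eqref{disc}, since $\nu(m_Kv)=t^{3\alpha+2\beta}$. For the fourth, note that the form $f_K\circ x_\alpha(r)t=f_*\circ vk^{-1}$ is bounded. Its leading coefficient is $f_K(1,0)t^{3\alpha+\beta}$, and $f_K(1,0)$ is a nonzero integer.

By Proposition~\ref{p:period}, $|\Phi_{f_K}(m_Kv)|\asymp X^{-1}|\mu_K(\kappa*\varphi)|$. A given form equals $f_K$ for at most six $K$. The Haar measure of $M$ is $t^{-\alpha}\dd r\dd t\dd k$, where $\mathrm dt$ is a Haar measure on $A$. Integrating over $v\in\mathcal U_1$ and summing over $K$, we get
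\[
\sum_{X<\Delta_K\le2X}|\mu_K(\kappa*\varphi)|^2\ll X^2\iiint\Sigma(x_\alpha(r)tk)\,t^{-\alpha}\dd r\dd t\dd k\ll X^2\int t^{\alpha+(1-\varepsilon)\beta}\dd t.
\]
The integrals are over the region \eqref{region}. In the second step we split the range of $r$ into $O(t^\alpha)$ periods and used \eqref{sigma}. In this region $t^{\alpha+\beta}\asymp X^{-1/4}t^{-\alpha/2}$ and $t^{-\beta}\ll X^{1/2}$. The integral of $t^{-\alpha/2}$ over $t^\alpha\gg1$, $t^{3\alpha+2\beta}\asymp X^{-1/2}$ is bounded. This gives $O(X^{7/4+\varepsilon})$.
\end{proof}

\subsection{The conclusion}

\begin{proof}[Proof of the Theorem]
(1) For $X\ge1$ consider the continuous seminorm
\[
p_X(\varphi)=\Big(X^{-3/4-\varepsilon}\sum_{\Delta_K\le X}|\bar\mu_K(\varphi)|^2\Big)^{1/2}
\]
on $\cS_0$. By Proposition~\ref{p:main} and \eqref{volume}, $\sup_Xp_X(\varphi)$ is finite for each $\varphi$. By the uniform boundedness principle, there is an $\ell_0$ such that $p_X\ll S_{\ell_0}$ uniformly in $X$. Choose $\ell$ as in (S2). Let $(\varphi_j)\subset\cS_0$ be an orthonormal basis of the completion of $\cS_0$ for $S_\ell$. Then $\cD_\ell(K)^2=\sum_j|\bar\mu_K(\varphi_j)|^2$, and so
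\[
\sum_{\Delta_K\le X}\cD_\ell(K)^2\ll X^{3/4+\varepsilon}\sum_jS_{\ell_0}(\varphi_j)^2\ll X^{3/4+\varepsilon}.
\]

(2) By (1), all but $O(X^{3/4+2\delta+\varepsilon})$ of the fields with $\Delta_K\le X$ satisfy $\cD_\ell(K)\le\Delta_K^{-\delta}$. Let $K$ be such a field, and put $R=\Delta_K^{\delta'}$.

Smooth the characteristic function of $\{\hgt\le2R\}$ by a fixed bump function on $H$ of small support. This gives $\chi\in C_c^\infty(\cL)$ with $0\le\chi\le1$, with $\chi=1$ on $\{\hgt\le R\}$, and with $S_\ell(\chi)\ll R^\ell$. We have $\int\chi\gg1$. By Siegel's mean value formula and Lemma~\ref{l:cusp},
\[
\int_\cL\chi=1+O(R^{-3}),\qquad\bar\mu_K(\chi)=1+O(R^{-3}\Delta_K^{\delta'}).
\]
For $\varphi\in\cS$, the function $\varphi-(\int\varphi/\int\chi)\chi$ lies in $\cS_0$. Applying the bound for $\cD_\ell(K)$ to it, we obtain
\[
\Big|\bar\mu_K(\varphi)-\int_\cL\varphi\Big|\ll\Delta_K^{-\delta}S_\ell(\varphi)+\big(\Delta_K^{-\delta}R^\ell+R^{-3}\Delta_K^{\delta'}\big)\Big|\int_\cL\varphi\Big|.
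\]
Since $\Delta_K^{-\delta}R^\ell=R^{-3}=\Delta_K^{-3\delta'}$, this proves (2).
\end{proof}

\begin{remark}
Part (2) also gives density at a polynomial scale. A bump function on a ball of radius $r$, centered in a fixed compact subset of $\cL$, has integral $\gg r^8$ and norm $S_\ell\ll r^{-\ell}$. So for every nonexceptional $K$ of large discriminant, the packet $Y_K$ meets all such balls of radius $\Delta_K^{-\delta/(\ell+9)}$.
\end{remark}

\end{document}
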